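# Sampling the syndromes of a quantum code under arbitrary weak noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that the sparse checks of a stabilizer code are measured for many rounds, and that every operation is accompanied by an arbitrary quantum channel within distance $\delta$ of the identity. Let $N$ be the size of the experiment. We prove that if $\delta$ is below a constant threshold and the distance of the code is at least $C\ln(N/\epsilon)$, then the whole measurement record, together with the final state, can be sampled classically within error $\epsilon$ in $(N/\epsilon)^{O(1)}$ time. For noise on the data qubits, this holds for every quantum LDPC code. For circuit-level noise, it holds if stabilizers of small weight are products of nearby checks, as in the surface code. The algorithm uses only intersections of $O(\ln(N/\epsilon))$ rare events, which here carry complex weights.

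## 1. Introduction and main results

**(1.1) The setup.** A quantum memory is run by measuring the checks of a code again and again. If the noise consists of random Pauli operators, the record of outcomes is easy to sample by the Gottesman–Knill theorem, see [AG04]. Physical noise also includes over-rotations, crosstalk and damping, and then different errors interfere. Can the record still be sampled in polynomial time, if the strength of the noise stays fixed while the code grows? We show that it can, for weak noise of any local form.

A *Pauli operator* is a tensor product of the matrices $1,X,Y,Z$. Its *weight* is the number of factors other than $1$. Let $g_1,\ldots,g_m$ be commuting Pauli operators, possibly with signs, on a set of *data qubits*. We call them *checks*, and we assume that their common fixed space, the *code space*, is non-zero. The *syndrome* $\operatorname{syn}E\in\mathbb F_2^m$ of a Pauli operator $E$ marks the checks that anticommute with $E$. The code has *distance at least $d$* if every Pauli operator of weight less than $d$ with zero syndrome is proportional to $g^y=\prod_jg_j^{y_j}$ for some $y\in\mathbb F_2^m$.

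Each check has an *ancilla* qubit. Syndrome extraction is the isometry
$$V\psi=\sum_{s\in\mathbb F_2^m}\Pi_s\psi\otimes|s\rangle,\qquad\text{where}\quad \Pi_s=\prod_{j=1}^m\frac{1+(-1)^{s_j}g_j}{2}.$$
Noise acts on *sites* $\Lambda_1,\ldots,\Lambda_k$, which are non-empty sets of data qubits and ancillas. We say that the system is *$\Delta$-sparse* if:

- every check and every site involves at most $\Delta$ qubits;
- every data qubit is involved in at least $1$ and at most $\Delta$ checks;
- every qubit lies in at least $1$ and at most $\Delta$ sites.

We fix a number $T$ of rounds and a set $I\subset\{1,\ldots,T-1\}\times\{1,\ldots,k\}$ of *locations*, ordered lexicographically. For each $i=(t,u)\in I$ we are given a quantum channel $\mathcal N_i$ on $\Lambda_u$. The data start in a state $\rho$ on the code space. In round $t$ we apply $V$ with fresh ancillas, then the channels of that round in order, and then we measure the ancillas, obtaining $x_t\in\mathbb F_2^m$. As usual, the last round is noiseless.

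The *record* is $x=(x_1,\ldots,x_T)$. Let $\rho_x$ be the corresponding unnormalized final state of the data, so that $\mathbf P(x)=\operatorname{tr}\rho_x$ is the probability of $x$. We let $N=T(m+k)$.

A site *touches* a check if it contains the ancilla or a data qubit of that check. We make the checks into a graph by joining two checks when some site touches both. The code is *$\kappa$-locally generated* if every Pauli operator $E$ of weight $\ell<d$ with zero syndrome is proportional to a product of checks, each within distance $\kappa\ell$ of a check that shares a qubit with $E$.

**(1.2) Theorem.** *For all positive integers $\Delta$ and $\kappa$ there are $\delta>0$ and $C$ with the following property. Let $0<\epsilon<1$. Suppose that the system is $\Delta$-sparse, that the code has distance at least $d\ge C\ln(N/\epsilon)$, and that*
$$\|\mathcal N_i-\mathrm{id}\|_\diamond\le\delta\quad\text{for all}\quad i\in I.\tag{1.2.1}$$
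*Suppose further that*

*(a) the code is $\kappa$-locally generated, or*

*(b) the sites of the locations in $I$ contain no ancillas.*

*Then a randomized classical algorithm, running in $(N/\epsilon)^{O(1)}$ time, produces a record $x$ from a distribution $\widetilde{\mathbf P}$, and a Pauli operator $E_x$, such that for every state $\rho$ on the code space*
$$\sum_x\bigl\|\rho_x-\widetilde{\mathbf P}(x)\,E_x\rho E_x\bigr\|_1\le\epsilon.\tag{1.2.2}$$
*In particular, $\sum_x|\mathbf P(x)-\widetilde{\mathbf P}(x)|\le\epsilon$. The implied constant depends only on $\Delta$ and $\kappa$.*

Here $\|\cdot\|_1$ is the trace norm and $\|\cdot\|_\diamond$ is the diamond norm. The channels are given by matrices with rational real and imaginary parts, and the time is also polynomial in their bit size. A toss of a coin with rational bias counts as one operation. In case (b), classical readout errors can be added to the sample afterwards.

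The algorithm also computes $\widetilde{\mathbf P}(x)$ deterministically for any given $x$. Applying the theorem with $\epsilon^2$ in place of $\epsilon$, we obtain the likelihood $\mathbf P(x)$ within *relative* error $\epsilon$, for all $x$ outside a set of probability at most $\epsilon$.

**(1.3) Example: the surface code under circuit-level noise.** Suppose that $V$ is implemented by a circuit of bounded depth with gates on at most two qubits. Let every preparation, gate, idle step and measurement come with a channel on its qubits that satisfies (1.2.1). We move each channel to the end of its round, conjugating it by the ideal gates it passes. This preserves (1.2.1), and the supports remain bounded. We obtain an experiment as in Section 1.1, with $\Delta$ depending only on the depth.

In the surface code or the toric code, the $X$-part and the $Z$-part of an operator of weight $\ell<d$ with zero syndrome are sums of contractible loops and of arcs that return to the same boundary. Each of them bounds a set of faces within distance $O(\ell)$ of it. Hence (a) holds with an absolute constant $\kappa$. Thus the surface code memory can be simulated in polynomial time for polynomially many rounds, under any sufficiently weak combination of rotations, crosstalk and damping.

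Condition (a) also holds if every operator of weight $\ell<d$ with zero syndrome is proportional to a product of at most $\kappa\ell$ checks. Indeed, a connected component of this set of checks that does not meet the operator multiplies to a scalar and can be dropped.

**(1.4) Connections.** The known polynomial-time simulations of coherent noise of fixed strength need special structure. Suzuki, Fujii and Koashi [SFK17] treated the repetition code by free fermions. Bravyi, Englbrecht, König and Peard [B+18] did the same for storage in the surface code when all rotations are about the $Z$-axis. This was extended to other planar graphs [VB20] and to classical readout errors [MA23].

Recently Darmawan, Kolesnyk and König [DKK26] studied the simulation of coherent crosstalk in the surface code. They proved that if rotations and crosstalk are combined, with angles that are multiples of $\pi/8$, then sampling syndromes within a multiplicative error would collapse the polynomial hierarchy. That theorem does not address error in total variation. Theorem 1.2 covers such combined noise for small angles.

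For general noise one uses truncated tensor networks [DP17], [BB25], expansions to a fixed order in the noise [M+25], or Monte Carlo methods [B+17], [HMF21], [S+26]. To our knowledge, none of these has both a proven error bound and polynomial cost at fixed noise strength. The question appears to have been open even for the surface code with ideal measurements and one layer of rotations about a generic axis. Replacing each channel by its Pauli twirl does not answer it: two successive rotations $e^{i\theta X}$ flip a qubit with probability about $4\theta^2$, and their twirls with probability about $2\theta^2$.

Thresholds for *correcting* coherent errors were recently proved in [H+26] and [TK26]. They do not provide a sampler. Our estimate of the final state in Section 4.3 is of their type, and the main content of Theorem 1.2 is the sampling of $x$.

Our starting point is Barvinok's theorem [Bar25] that the probability of avoiding many rare, sparsely dependent events is determined by their intersections of logarithmic order. Coudron, Gullans, Nelson, Rajakumar and Tan [C+26] used a theorem of this kind for output probabilities of shallow circuits, where only logarithmically many output bits are exceptional. In a typical record, a constant fraction of the measurements report an error.

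## 2. The method of the proof and preliminaries

**(2.1) The method.** We take three things from [Bar25]. The first is to compute an exponentially small probability, within a small relative error, from logarithmically many rare events at a time. The second is Statement II of the induction there: if a few factors of the integrand are replaced by arbitrary bounded ones, the integral grows at most exponentially in their number. The third is to discard exceptional sections by the Markov inequality.

Our factors are the channels, and our sections are the observed parts of the record. The weight of a section is exactly its probability, so the Markov inequality yields a form of Statement II for almost all records (Section 2.7). We then show that this bound alone determines the conditional probability of the next bit, through a linear program of polynomial size.

Several other ideas are borrowed. Certifying a marginal probability by a linear program is due to Moitra [Moi19], see also [WY24]. Exchanging a cluster between two configurations is the disagreement argument of van den Berg [Ber93], which we use for complex weights. Norm bounds on fault paths are as in [AGP06], and Lemma 2.4 is the usual minimum weight argument [D+02], [Got14]. Linked loops in a polymer expansion occur in [MM79]. Local generation is akin to the conditions of [BHM10] and [YL25].

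**(2.2) Faults.** We join two distinct points $(t,u)$ and $(t',u')$ of $\{1,\ldots,T\}\times\{1,\ldots,k\}$ if $|t-t'|\le1$ and the sites $\Lambda_u,\Lambda_{u'}$ touch a common check. Closed neighborhoods in this graph have at most $D=3\Delta^3(\Delta+1)$ points. The distance in it is
$$\max\{|t-t'|,\ \operatorname{dist}(u,u')\},$$
where distinct sites that touch a common check are at distance $1$. Adjacency and connectedness of locations refer to this graph.

A *fault* $F$ assigns to each location $i$ a Pauli operator $F_i$ on its site. Ignoring phases, faults form a vector space over $\mathbb F_2$, which we write additively. We let $|F|=|\operatorname{supp}F|$.

We keep the ancillas of all rounds and measure them at the end. Without noise, the final state is $\rho_0=\rho\otimes|0\rangle\langle0|$. For a Pauli operator $E$ on the data we have $VE=(E\otimes X^{\operatorname{syn}E})V$. Accordingly, if $F_i$ has data part $E_i$, we let $\widehat F_i$ be $F_i$ tensored with $X^{\operatorname{syn}E_i}$ on the ancillas of every later round. Let $\widehat F$ be the product of all $\widehat F_i$, with later locations on the left. Inserting $F$ in the noiseless experiment is the same as applying $\widehat F$ at the end.

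The record produced by $F$ is $x(F)$, where
$$x_t(F)=s_t(F)+a_t(F).\tag{2.2.1}$$
Here $s_t(F)$ is the sum of $\operatorname{syn}E_i$ over the rounds before $t$, and $a_t(F)$ marks the ancillas flipped by the operators $F_i$ of round $t$. In particular, $x_T(F)=s_T(F)$ is the syndrome of the data part of $\widehat F$.

We order the bits $(t,j)$ of a record lexicographically. The *detector* $(t,j)$ is $x_{t,j}+x_{t-1,j}$, where $x_0=0$. The first $v$ bits and the first $v$ detectors determine each other. The detector $(t,j)$ of $x(F)$ depends only on the locations in rounds $t-1$ and $t$ whose sites touch $g_j$, and these are pairwise adjacent. Hence:

(2.2.2) *If $\operatorname{supp}F\subset\Theta$ and a detector vanishes on $F$, then it vanishes on the restriction of $F$ to each connected component of $\Theta$.*

A *prefix* is an initial segment of a record. We say that $F$ *explains* a prefix $x$ if $x(F)$ begins with $x$. A *lightest* explanation is one with the smallest $|F|$.

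**(2.3) Configurations and polymers.** We write
$$\mathcal N_i(\sigma)=\sigma+\sum_{P_i,Q_i}c_i(P_i,Q_i)\,P_i\sigma Q_i,$$
where the sum is over pairs of Pauli operators on the site. The coefficients are the matrix entries, in the Bell basis, of $(\mathcal N_i-\mathrm{id})\otimes\mathrm{id}$ applied to a maximally entangled state. Hence $|c_i(P_i,Q_i)|\le\delta$.

A *configuration* $\xi$ assigns to each location a *letter*: either $0$, of weight $1$, or a pair $(P_i,Q_i)$, of weight $c_i(P_i,Q_i)$. The pair $(1,1)$ is different from the letter $0$. Let $c(\xi)$ be the product of the weights, and let $\operatorname{supp}\xi$ be the set of locations with non-zero letters. Reading $0$ as the identity, we get two faults $P=P_\xi$ and $Q=Q_\xi$.

The final state before measurement is $\sum_\xi c(\xi)\widehat P\rho_0\widehat Q^*$. Hence the probability of a prefix $x$ is
$$\mathbf P(x)=\sum_\xi W_x(\xi),\qquad W_x(\xi)=\begin{cases}c(\xi)\operatorname{tr}\bigl(\rho_0U_\xi\bigr)&\text{if }P_\xi\text{ explains }x,\\0&\text{otherwise,}\end{cases}\tag{2.3.1}$$
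where $U_\xi=\widehat Q^*\widehat P$. We regard $W_x$ as a complex measure on configurations.

A *polymer* $\gamma$ is a non-empty connected set $\Gamma\subset I$ with a letter at each point, such that at least a third of the letters are non-zero. Its *size* is $|\gamma|=|\Gamma|$. Let $A_\gamma$ be the event that $\xi$ has these letters on $\Gamma$ and the letter $0$ at all locations outside $\Gamma$ that are adjacent to it. A *family* $\alpha$ is a set of polymers whose underlying sets are pairwise disjoint and non-adjacent. We let $|\alpha|=\sum_{\gamma\in\alpha}|\gamma|$ and $A_\alpha=\bigcap_{\gamma\in\alpha}A_\gamma$.

A polymer is *adapted* to a set $S\subset I$ if its zero letters lie in $S$ and no point of $S\setminus\Gamma$ is adjacent to $\Gamma$. In that case, $A_\gamma$ is exactly the event that $\gamma$, with its letters, is a component of $S\cup\operatorname{supp}\xi$.

**(2.4) Lemma.** *Let $S$ be the union of the supports of at most two faults, each a lightest explanation of $x$ or of an initial segment of $x$. If $P_\xi$ explains $x$, then every component of $S\cup\operatorname{supp}\xi$, with the letters of $\xi$, is a polymer.*

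*Proof.* Let $\Gamma$ be a component and let $R$ be one of the faults. By (2.2.2) applied to $R+P_\xi$, replacing $R$ by $P_\xi$ on $\Gamma$ gives another explanation of the same segment. Hence $|\Gamma\cap\operatorname{supp}R|\le|\Gamma\cap\operatorname{supp}\xi|$, and so $|\Gamma|\le3|\Gamma\cap\operatorname{supp}\xi|$. ∎

We now fix the constants
$$K=\kappa\Delta+1,\qquad B=D^{2K+2}\bigl(16^\Delta+2\bigr)^{2K+4},\qquad\lambda=B^{-12},\qquad\delta=\lambda^3 .$$
Two sets $\Gamma,\Gamma'$, or polymers on them, are *near* if
$$\operatorname{dist}(\Gamma,\Gamma')\le K\min\{|\Gamma|,|\Gamma'|\}.$$
Let $o$ be a point of the graph, regarded as a set of size $1$. An ordered pair $(\alpha,\beta)$ of families is *rooted* at $o$ if $\alpha\cup\beta\cup\{o\}$ is connected under nearness. The *size* of the pair is $|\alpha|+|\beta|$.

**(2.5) Lemma.** *There are at most $B^\ell$ pairs of size $\ell$ rooted at $o$, and they can be listed in $B^{O(\ell)}N^{O(1)}$ time. There are at most $NB^\ell$ polymers of size $\ell$.*

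*Proof.* The case $\ell=0$ is clear. For $\ell\ge1$, choose a spanning tree of the nearness relation, rooted at $o$, and join each polymer $\gamma$ to its parent by a path of length at most $K|\gamma|$. This places $o$ and all the polymers in a connected set of at most $1+(K+1)\ell$ points. That set is the range of a walk from $o$ with $2(K+1)\ell$ steps, where pauses are allowed. For each of the two families, each point is either absent or carries one of at most $16^\Delta+1$ letters. These data determine the pair. Finally, $(\{\gamma\},\emptyset)$ is rooted at every point of $\gamma$. ∎

It follows that for every positive integer $L$,
$$\sum_{|\gamma|>L}\lambda^{|\gamma|}\le N4^{-L}.\tag{2.5.1}$$

**(2.6) Lemma.** *For a family $\alpha$, let $\sigma_\alpha=\sum_{\xi\in A_\alpha}c(\xi)\widehat P\rho_0\widehat Q^*$. Then $\|\sigma_\alpha\|_1\le\lambda^{|\alpha|}$. Consequently,*
$$\sum_x|W_x(A_\alpha)|\le\lambda^{|\alpha|},$$
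*where $x$ ranges over the prefixes of any given length.*

*Proof.* The event $A_\alpha$ prescribes the letters at some locations and leaves the others free. Summing over a free letter restores the channel $\mathcal N_i$. Thus $\sigma_\alpha$ is the output of the experiment in which some channels are replaced by the identity, and at least $|\alpha|/3$ others by maps $\sigma\mapsto cP_i\sigma Q_i$ with $|c|\le\delta$. Channels do not increase the trace norm of any matrix, which proves the first claim. The numbers $W_x(A_\alpha)$ are the traces of the diagonal blocks of $\sigma_\alpha$, and the trace norms of these blocks sum to at most $\|\sigma_\alpha\|_1$. ∎

**(2.7) Regular prefixes.** Fix $0\le v<mT$, and let $(t,j)$ be the bit with number $v+1$. The channels after round $t$ do not affect the first $v+1$ bits. In case (b), neither do those of round $t$. From here to the end of Section 3, we delete these locations from $I$. A lightest explanation of $v$ bits does not use them.

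We choose the root $o=(t,u)$, where $\Lambda_u$ touches $g_j$. Let $h(\alpha)$ be the smallest size of a rooted pair that has $\alpha$ as a member. For families with $h(\alpha)<\infty$, let
$$b(\alpha)=B^{2h(\alpha)}\lambda^{|\alpha|}.$$
These numbers do not depend on the observed bits. Given an integer $M\ge1$, we call a prefix $x$ of length $v$ *regular* if $\mathbf P(x)>0$ and
$$|W_x(A_\alpha)|\le M\,b(\alpha)\,\mathbf P(x)\quad\text{whenever}\quad h(\alpha)<\infty.\tag{2.7.1}$$
This is our form of Statement II. By the Markov inequality and Lemma 2.6, condition (2.7.1) fails for a given $\alpha$ with probability at most $B^{-2h(\alpha)}/M$. At most $B^\ell$ families have $h(\alpha)=\ell$. Hence
$$\mathbf P(x\text{ is not regular})\le2/M.\tag{2.7.2}$$

We will deduce Theorem 1.2 from the following result.

**(2.8) Theorem.** *Let $L$ be a positive integer with $\Delta L<d$. Given a regular prefix $x$ and a lightest explanation $R$ of it, one can compute the conditional probability that the next detector equals $1$ within additive error $26M^24^{-L}$. The computation is deterministic, does not depend on $\rho$, and takes time polynomial in $B^L$, $N$ and $\ln M$.*

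## 3. Proof of Theorem 2.8

**(3.1) A measure on families.** We call a fault $F$ *quiet* if the first $v$ bits of $x(F)$ vanish, and *silent* if $x(F)=0$. A quiet fault has $x_\tau(F)=0$ for all $\tau<t$.

Let $S=\operatorname{supp}R$. We identify a polymer or a family $\alpha$ with the configuration that has its letters and is $0$ elsewhere. Let $R_\alpha$ be the restriction of $R$ to its underlying set, and let $G_\alpha=P_\alpha+Q_\alpha$. We call a polymer $\gamma$ *valid* if it is adapted to $S$, the fault $P_\gamma+R_\gamma$ is quiet, and $G_\gamma$ is silent. Then $Q_\gamma+R_\gamma$ is quiet too.

Suppose that $W_x(\xi)\ne0$. Then $P_\xi+R$ is quiet. Also $G_\xi$ is silent, since otherwise $U_\xi$ flips an ancilla and $\operatorname{tr}(\rho_0U_\xi)=0$. By Lemma 2.4 and (2.2.2), the components of $S\cup\operatorname{supp}\xi$ form a family of valid polymers that covers $S$. Conversely, every such family arises from exactly one $\xi$, and $P_\xi$ explains $x$.

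For the rest of this section, all families consist of valid polymers. We define a complex measure $\mu$ on families by $\mu(\zeta)=W_x(\zeta)/\mathbf P(x)$ if $\zeta$ covers $S$, and $\mu(\zeta)=0$ otherwise. We also write $\mu(\cdot)$ for the integral of a function. Let $[\alpha]$ be the function on families that equals $1$ at $\zeta$ if $\alpha\subset\zeta$, and $0$ otherwise. These functions form a basis, and by (2.7.1),
$$\mu(1)=1\qquad\text{and}\qquad|\mu([\alpha])|\le Mb(\alpha)\quad\text{whenever}\quad h(\alpha)<\infty.\tag{3.1.1}$$

Let $f(\zeta)\in\{0,1\}$ be the value of the detector $(t,j)$ on $P_\zeta$. By (2.3.1), the probability we want is $\mu(f)$. At most one member of a family affects this detector, and that member is near $o$. In particular, $f$ is the sum of $[\{\gamma\}]$ over the valid $\gamma$ with $f(\{\gamma\})=1$.

For faults $F$ and $G$, let $\langle F,G\rangle\in\mathbb F_2$ be the parity of the number of pairs of locations $i<i'$ such that $\widehat F_i$ anticommutes with $\widehat G_{i'}$. This form is bilinear. In the surface code it is a linking number of loops in space-time, so it need not vanish for non-adjacent polymers. This is the reason for our definition of nearness.

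**(3.2) Lemma.** *Let $\Gamma,\Gamma'\subset I$ be connected sets that are not near, the smaller of which has at most $L$ points. If $F$ is quiet and supported in $\Gamma$, and $G$ is silent and supported in $\Gamma'$, then $\langle F,G\rangle=0$.*

*Proof.* Let $\Gamma_0$ be the smaller set and let $\ell=|\Gamma_0|$. It occupies rounds $t_0,\ldots,t_1$, where $t_1-t_0<\ell$. Call a location of the other set *concurrent* if its round lies in $[t_0-1,t_1+1]$. Its distance in time from each point of $\Gamma_0$ is at most $\ell$, so its site is at distance more than $K\ell$ from every site of $\Gamma_0$. This has two consequences.

(i) Hatted operators at a concurrent location commute with those at the locations of $\Gamma_0$. Indeed, a hatted operator acts only on the data qubits of its site and on the ancillas of checks touched by that site.

(ii) Let $E$ be a Pauli operator with zero syndrome on the data qubits in the sites of $\Gamma_0$. Its weight is at most $\Delta\ell<d$, so it is proportional to some $g^y$. In case (a), we can choose $y$ so that no concurrent location touches a check in $y$. Indeed, with $y$ given by local generation, a site touching such a check is within distance $\kappa\Delta\ell+1\le K\ell$ of a site of $\Gamma_0$.

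*Suppose that $\Gamma_0=\Gamma'$.* Since $G$ is silent, $\widehat G$ is proportional to $g^y$, with $y$ as in (ii), tensored with operators $Z^{z_\tau}$ on the ancillas of the rounds $\tau\in[t_0,t_1]$. Each $z_\tau$ is supported on checks touched by the sites of $\Gamma_0$. Let $e=y+\sum_\tau z_\tau$.

Locations of $F$ after round $t_1$ contribute nothing to $\langle F,G\rangle$. Neither do those in rounds $t_0,\ldots,t_1$, by (i). An earlier location $i$, with data part $E_i$, contributes the commutation bit of $\widehat F_i$ and $\widehat G$, which is $e\cdot\operatorname{syn}E_i$. Hence
$$\langle F,G\rangle=e\cdot s_{t_0}(F).$$
In case (b) we have $t_0<t$, and so $s_{t_0}(F)=x_{t_0}(F)=0$. In case (a) we have $x_{t_0-1}(F)=0$, since $t_0\le t$. By (2.2.1), the vector $s_{t_0}(F)=s_{t_0}(F)+x_{t_0-1}(F)$ is then supported on checks touched by the locations of $\Gamma$ in round $t_0-1$. These locations are concurrent, so they touch no check in $e$. In both cases $\langle F,G\rangle=0$.

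*Suppose that $\Gamma_0=\Gamma$.* If $t_1\ge t-1$, then every location of $\Gamma'$ that comes after a location of $\Gamma$ is concurrent, and we are done by (i). Otherwise, $x_{t_1+1}(F)=0$. Thus the data part of $\widehat F$ has zero syndrome and is proportional to $g^y$, with $y$ as in (ii), and $\widehat F$ acts trivially on the ancillas of the rounds after $t_1$.

By (i), only the locations $i'$ of $G$ after round $t_1$ contribute. Each contributes $y\cdot\operatorname{syn}E_{i'}$, where $E_{i'}$ is the data part of $G_{i'}$. Since $G$ is silent,
$$\langle F,G\rangle=y\cdot\bigl(s_T(G)+s_{t_1+1}(G)\bigr)=y\cdot a_{t_1+1}(G).$$
This vanishes by (ii) in case (a), and because $a_{t_1+1}(G)=0$ in case (b). ∎

For a rooted pair $(\alpha,\beta)$, let $\chi_{\alpha,\beta}(\zeta)=1$ if the members of $\zeta$ that are near some element of $\alpha\cup\beta\cup\{o\}$ are exactly the members of $\alpha$. Otherwise, let $\chi_{\alpha,\beta}(\zeta)=0$.

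**(3.3) Lemma.** *For every rooted pair $(\alpha,\beta)$ of size at most $L$, one can compute in polynomial time a vector $(w_1,w_2)\in\mathbb C^2$, independent of $\rho$, such that $\max\{|w_1|,|w_2|\}=1$ and*
$$\bigl(\mu(\chi_{\alpha,\beta}),\ \mu(\chi_{\beta,\alpha})\bigr)\quad\text{is a multiple of}\quad(w_1,w_2).$$

*Proof.* We have $\mathbf P(x)\mu(\chi_{\alpha,\beta})=\sum_\eta W_x(\alpha\cup\eta)$. Here $\eta$ ranges over the families that have no member near an element of $\alpha\cup\beta\cup\{o\}$ and for which $\alpha\cup\eta$ covers $S$.

If $\beta$ covers a point of $S$ that $\alpha$ does not, there is no such $\eta$, and we take $(w_1,w_2)=(0,1)$. If instead $\alpha$ covers a point of $S$ that $\beta$ does not, we take $(1,0)$. So assume that $\alpha$ and $\beta$ cover the same part of $S$. Then $R_\alpha=R_\beta$, and the same families $\eta$ occur in both sums.

For $i<i'$, the factors of $U_\xi$ appear in the order $\widehat Q_i,\widehat Q_{i'},\widehat P_{i'},\widehat P_i$. Moving the factors of $\alpha$ to the left of those of $\eta$, we get
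$$U_{\alpha\cup\eta}=(-1)^{\langle P_\alpha,G_\eta\rangle+\langle Q_\eta,G_\alpha\rangle}\,U_\alpha U_\eta .$$
We apply Lemma 3.2 to each pair consisting of a member of $\alpha$ and a member of $\eta$. It gives
$$\langle P_\alpha,G_\eta\rangle=\langle R_\alpha,G_\eta\rangle\qquad\text{and}\qquad\langle Q_\eta,G_\alpha\rangle=\langle R_\eta,G_\alpha\rangle=\langle R+R_\alpha,G_\alpha\rangle .$$

The operator $U_\alpha$ flips no ancilla, and its data part has zero syndrome and weight at most $\Delta L<d$. Hence $\rho_0U_\alpha=\omega(\alpha)\rho_0$ for a scalar $\omega(\alpha)$ that does not depend on $\rho$. We find it by writing the data part as a product of checks, using Gaussian elimination. Let
$$w(\alpha)=(-1)^{\langle R+R_\alpha,G_\alpha\rangle}\,\omega(\alpha)\,c(\alpha).$$
Then
$$\mathbf P(x)\,\mu(\chi_{\alpha,\beta})=w(\alpha)\sum_\eta(-1)^{\langle R_\alpha,G_\eta\rangle}c(\eta)\operatorname{tr}(\rho_0U_\eta).$$
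The sum does not change when $\alpha$ and $\beta$ are exchanged. So we take the vector $(w(\alpha),w(\beta))$, divided by an entry of the largest modulus. If this vector is zero, we take $(1,0)$. ∎

**(3.4) The linear program.** By inclusion-exclusion,
$$\chi_{\alpha,\beta}=\sum_{\alpha'}(-1)^{\#(\alpha'\setminus\alpha)}[\alpha'],\tag{3.4.1}$$
where $\alpha'$ ranges over the families containing $\alpha$ in which every member is near an element of $\alpha\cup\beta\cup\{o\}$. Each pair $(\alpha',\beta)$ is rooted.

Suppose that $(\alpha,\beta)$ has size at most $L$. For each $\ell$, at most $B^\ell$ terms of (3.4.1) have $|\alpha'|+|\beta|=\ell$. They satisfy $h(\alpha')\le\ell$ and $|\alpha'|\ge\ell-L$. Hence, summing over the terms of (3.4.1),
$$\sum_{\alpha'}b(\alpha')\le\sum_{\ell\le L}B^{3\ell}+\sum_{\ell>L}B^{3\ell}\lambda^{\ell-L}\le3B^{3L}\tag{3.4.2}$$
and
$$\sum_{\alpha':\ h(\alpha')>2L}b(\alpha')\le\sum_{\ell>2L}B^{3\ell}\lambda^{\ell/2}\le B^{-6L}.\tag{3.4.3}$$

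We look for a complex measure $\nu$ on families, specified by its values on the basis. We set $\nu([\alpha])=0$ when $h(\alpha)>2L$. The remaining values are unknowns, subject to
$$\nu(1)=1,\qquad|\nu([\alpha])|\le Mb(\alpha),\tag{3.4.4}$$
and, for every rooted pair of size at most $L$ with its vector $(w_1,w_2)$,
$$\bigl|w_1\nu(\chi_{\beta,\alpha})-w_2\nu(\chi_{\alpha,\beta})\bigr|\le2MB^{-6L}.\tag{3.4.5}$$
This system has a solution. Indeed, by (3.1.1), Lemma 3.3 and (3.4.3), we can take $\nu([\alpha])=\mu([\alpha])$ whenever $h(\alpha)\le2L$.

To get a linear program, we impose each bound on the real and imaginary parts separately. By Lemma 2.5, the program has $B^{O(L)}$ unknowns and constraints. We can write it down and solve it within the stated time. Let $\nu$ be any solution. It satisfies the inequalities in (3.4.4) and (3.4.5) with the right hand sides doubled. We output the point of $[0,1]$ closest to $\nu(f)$.

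**(3.5) Every solution gives the right answer.** For any two families $\zeta$ and $\zeta'$, exactly one rooted pair satisfies $\chi_{\alpha,\beta}(\zeta)\chi_{\beta,\alpha}(\zeta')=1$. Namely, take the component of $o$ in $\zeta\cup\zeta'\cup\{o\}$ under nearness, and let $\alpha$ and $\beta$ be its intersections with $\zeta$ and $\zeta'$. For this pair, $f(\zeta)=f(\alpha)$ and $f(\zeta')=f(\beta)$. Integrating $f(\zeta)-f(\zeta')$ against $\mu\times\nu$, we obtain
$$\mu(f)-\nu(f)=\sum_{(\alpha,\beta)\text{ rooted}}\bigl(f(\alpha)-f(\beta)\bigr)\,\mu(\chi_{\alpha,\beta})\,\nu(\chi_{\beta,\alpha}).\tag{3.5.1}$$

Consider first the pairs of size at most $L$, of which there are at most $2B^L$. For $f(\alpha)=1$ and $f(\beta)=0$, the terms $(\alpha,\beta)$ and $(\beta,\alpha)$ add up to
$$\mu(\chi_{\alpha,\beta})\nu(\chi_{\beta,\alpha})-\mu(\chi_{\beta,\alpha})\nu(\chi_{\alpha,\beta})=r\bigl(w_1\nu(\chi_{\beta,\alpha})-w_2\nu(\chi_{\alpha,\beta})\bigr),$$
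where $r$ is the multiplier in Lemma 3.3. By (3.1.1) and (3.4.2), $|r|\le3MB^{3L}$. So these pairs contribute to (3.5.1) at most
$$2B^L\cdot3MB^{3L}\cdot4MB^{-6L}=24M^2B^{-2L}$$
in absolute value.

For the pairs of size greater than $L$, we expand both factors by (3.4.1). Each resulting term involves a rooted pair $(\alpha',\beta')$ of some size $\ell>L$, and its absolute value is at most
$$2M^2b(\alpha')b(\beta')\le2M^2B^{4\ell}\lambda^\ell=2M^2B^{-8\ell}.$$
There are at most $B^\ell$ such pairs, and each arises from at most $2^\ell$ pairs $(\alpha,\beta)$. Their total is at most $2M^2\sum_{\ell>L}B^{-6\ell}\le2M^2B^{-6L}$.

Since $B\ge2$, we conclude that $|\mu(f)-\nu(f)|\le26M^24^{-L}$. ∎

## 4. Proof of Theorem 1.2

Let $M=\lceil8N/\epsilon\rceil$, and let $L$ be the smallest integer with $4^L\ge120M^3/\epsilon$. Then $L=O(\ln(N/\epsilon))$, and we choose $C$ so that $\Delta L<d$.

**(4.1) Keeping a lightest explanation.** With each prefix of length $v$ we associate a fault $R^v$, starting from $R^0=0$. If $R^v$ explains the first $v+1$ bits, we let $R^{v+1}=R^v$. Otherwise, we search through the faults $G$ with connected support of size at most $L$. We let $R^{v+1}$ be the lightest $R^v+G$ that explains these bits, breaking ties by a fixed rule. If there is none, we keep $R^v$. By Lemma 2.5, this takes polynomial time.

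We claim that, for a record drawn from $\mathbf P$,
$$\mathbf P(\text{some }R^v\text{ is not a lightest explanation})\le N^24^{-L}.\tag{4.1.1}$$

Let $x$ be a prefix of length $v+1$ with $\mathbf P(x)>0$ at which the first failure occurs. By (2.3.1), $x$ has an explanation, and we let $R^*$ be a lightest one. The fault $R^v$ does not explain $x$, since otherwise it would be a lightest explanation.

We split $R^v+R^*$ according to the components of its support. By (2.2.2), the first $v$ detectors vanish on each piece. Exactly one piece $G$ has the next detector equal to $1$. Adding a piece to $R^v$ cannot make it lighter, and the changes of weight add up over the pieces. So $|R^v+G|\le|R^*|$, and $R^v+G$ is a lightest explanation of $x$. Since the search failed, $|G|>L$.

Let $S=\operatorname{supp}R^v\cup\operatorname{supp}R^*$. By Lemma 2.4, every $\xi$ with $W_x(\xi)\ne0$ lies in $A_\gamma$ for exactly one polymer $\gamma$ that is adapted to $S$ and contains $\operatorname{supp}G$. Therefore,
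$$\mathbf P(x)\le\sum_{|\gamma|>L}|W_x(A_\gamma)|.$$
We sum over such $x$, using Lemma 2.6 and (2.5.1), and then over $v$. This proves (4.1.1).

**(4.2) The record.** We generate the record bit by bit. At each step we run the algorithm of Theorem 2.8 with $R=R^v$ and toss a coin for the next detector. If the linear program has no solution, we use a fair coin. This defines $\widetilde{\mathbf P}$, and the total time is $(N/\epsilon)^{O(1)}$.

We couple this process with the true one until they first differ. By Theorem 2.8, (2.7.2) and (4.1.1), the first difference occurs at any given step with probability at most $26M^24^{-L}+2/M+N^24^{-L}$. Hence
$$\sum_x|\mathbf P(x)-\widetilde{\mathbf P}(x)|\le2N\bigl(26M^24^{-L}+2/M+N^24^{-L}\bigr).\tag{4.2.1}$$

**(4.3) The final state.** For a full record $x$, let $R=R^{mT}$, and let $E_x$ be the data part of $\widehat R$ without its phase. Suppose that $R$ is a lightest explanation of $x$, and let $S=\operatorname{supp}R$. We have
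$$\rho_x=\sum_\xi c(\xi)\,\langle x|\widehat P\rho_0\widehat Q^*|x\rangle,$$
and a term vanishes unless both $P$ and $Q$ explain $x$.

Consider a non-zero term for which all components of $S\cup\operatorname{supp}\xi$ have at most $L$ points. By (2.2.2), the restrictions of $P+R$ and $Q+R$ to each component produce the zero record. Since $\Delta L<d$, their data parts are proportional to products of checks. So the term is a scalar multiple of $E_x\rho E_x$.

Let $\theta_x$ be the sum of the other terms. By Lemma 2.4, it is the sum over the union of the events $A_\gamma$, where $\gamma$ is adapted to $S$ and $|\gamma|>L$. By inclusion-exclusion, $\theta_x$ is a signed sum of the blocks $\langle x|\sigma_\alpha|x\rangle$ over the non-empty families $\alpha$ of such polymers. Summing over the records under consideration, and using Lemma 2.6 and (2.5.1), we get
$$\sum_x\|\theta_x\|_1\le\prod_{|\gamma|>L}\bigl(1+\lambda^{|\gamma|}\bigr)-1\le2N4^{-L}.$$

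Comparing traces, we have $\rho_x-\theta_x=(\mathbf P(x)-\operatorname{tr}\theta_x)E_x\rho E_x$. Hence $\|\rho_x-\mathbf P(x)E_x\rho E_x\|_1\le2\|\theta_x\|_1$. For the remaining records this norm is at most $2\mathbf P(x)$, and (4.1.1) applies. Thus
$$\sum_x\|\rho_x-\mathbf P(x)E_x\rho E_x\|_1\le(4N+2N^2)4^{-L}.$$
Together with (4.2.1) and $N\le M$, this bounds the left hand side of (1.2.2) by $4N/M+60M^34^{-L}\le\epsilon$. ∎

## 5. Concluding remarks

**(5.1) Comparison with interpolation.** In [Bar25], Statement II is proved together with the absence of complex zeros, and the probability is then computed by interpolation. Once some detectors fire, zeros cannot be excluded at any noise strength. For example, if the only noise consists of successive rotations $e^{i\theta X}$ and $e^{i\theta'X}$ of one qubit, the probability of a flip is $\sin^2(\theta+\theta')$. The linear program never divides by such a quantity. It needs only (2.7.1), and records for which cancellations destroy (2.7.1) are unlikely to be observed.

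**(5.2) Limitations.** Our threshold $\delta$ is very small and the degree of the polynomial is very large, so the theorem concerns complexity and does not give a practical simulator. It also requires $\epsilon\ge Ne^{-d/C}$, and so it does not estimate the logical error rate, which can be exponentially small in $d$.

Local generation enters only through (ii) in the proof of Lemma 3.2. We do not know whether it can be dropped when the ancillas are noisy. Nor have we treated circuits whose noiseless measurements have random outcomes, as in lattice surgery or preparation from a product state.
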